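\documentclass[12pt]{article}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[english]{babel}
\usepackage[left=3cm, right=3cm, top=2cm, bottom=3cm]{geometry}
\usepackage{hyperref}

\newcounter{theorems}
\newtheorem{prop}[theorems]{Proposition}
\newtheorem{thm}[theorems]{Theorem}
\newtheorem{cor}[theorems]{Corollary}
\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\newtheorem{lem}[mytheorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorems]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorems]{Remark}

\def\s{\sigma}
\def\e{\varepsilon}
\def\E{\mathcal E}
\def\U{\mathcal U}
\def\rr{\mathbb R}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\ord}{ord}

\title{High emergence is topologically generic\\ in every dissipative Newhouse domain}
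\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a closed manifold and $1\le r\le\infty$. We prove that in any open subset of $\Diff^r(M)$ with a persistent homoclinic tangency of a sectionally dissipative saddle, a topologically generic diffeomorphism has stretched exponential emergence, of order at least one. This answers, in the sense of Baire category, the question of P.~Berger and J.~Bochi whether the Newhouse phenomenon implies high emergence. The bound holds on every open set that meets the stable manifold of the saddle. The constant one is the best universal constant; on surfaces it can be increased by the stable dimension of any horseshoe containing the saddle. We also show that the volume attracted by the sinks of large period obeys no rate of decay. The proof rests on a lemma, resembling Shilin's capture lemma, in which a set of fixed volume is shared among arbitrarily many sinks with prescribed statistics.
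\end{abstract}

\section{Introduction}

A diffeomorphism with infinitely many sinks has infinitely many physical measures. This does not yet make its statistics complicated. If the basins shrink quickly, a short list of measures describes all but a tiny share of the initial conditions. P.~Berger \cite{B1} proposed to study the length of such a list as a function of the required precision.

Throughout the paper $M$ is a closed Riemannian manifold of dimension at least two and $\Leb$ is its volume. The distance between probability measures is the Wasserstein distance
$$W(\mu,\nu)=\sup\Big\{\int\psi\,d\mu-\int\psi\,d\nu \;:\; \psi \text{ is $1$-Lipschitz}\Big\},$$
and $e_n(z)=\frac1n\sum_{j<n}\delta_{F^j(z)}$ is the $n$-th empirical measure of a point $z$ under a map $F$.

\begin{defin}[Emergence, \cite{B1}]
Let $Y\subset M$ be open. The \emph{emergence} $\E_{F,Y}(\e)$ of $F$ on $Y$ at scale $\e$ is the least $N$ for which there are probability measures $\mu_1,\dots,\mu_N$ with
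$$\limsup_{n\to\infty}\int_Y\min_i W(e_n(z),\mu_i)\,d\Leb(z)\le\e .$$
The \emph{order of emergence} is
$$\ord(F,Y)=\limsup_{\e\to0}\frac{\log^+\log\E_{F,Y}(\e)}{\log(1/\e)}.$$
\end{defin}

The usual emergence corresponds to $Y=M$, and both quantities can only grow with $Y$. If the basins of finitely many physical measures cover almost all of $M$, the emergence is bounded. For the identity map it grows like $\e^{-\dim M}$. The emergence is called \emph{high} if it has no polynomial upper bound, which is certainly the case when the order is positive.

Berger conjectured that high emergence is typical in many open classes of systems; see \cite{B1} and the surveys \cite{B2,B3}. Berger and Bochi \cite{BBo} found an open set of surface diffeomorphisms where the order generically equals~$2$, the largest possible value. They left open whether the Newhouse phenomenon itself typically implies high emergence. Their result does not reach the classical situation in which area is contracted, since there the order is less than~$2$ (Remark~\ref{rem:sharp}). We give a positive answer for topological genericity. The terms used in the statement are recalled in Section~\ref{sec:prelim}.

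\begin{mytheorem}\label{thm:main}
Let $1\le r\le\infty$ and let $U\subset\Diff^r(M)$ be an open set with a persistent tangency associated with a sectionally dissipative periodic saddle $p$. Then for a topologically generic $F\in U$ and every open set $Y$ that meets $W^s(\orb p)$ we have
$$\ord(F,Y)\ge1.$$
If $\dim M=2$, then moreover $\ord(F,Y)\ge 1+d_s(\Lambda)$ for every horseshoe $\Lambda$ that contains $p$, where $d_s$ is the stable dimension.
\end{mytheorem}

To our knowledge, only \emph{density} of high emergence was known in general Newhouse domains, and only on surfaces. It was obtained by S.~Kiriki, Y.~Nakano and T.~Soma \cite{KNS} for finite $r$, and by P.~Berger and S.~Biebler \cite{BBi} for $2\le r\le\infty$ and in the analytic case. The lower bound for the order in \cite{BBi} is the unstable dimension of a horseshoe, which is less than one. In both works the emergence comes from a wandering domain whose empirical measures diverge.

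In Theorem~\ref{thm:main} it comes from sinks. This may be unexpected, because a sink born near a tangency has an immediate basin that is exponentially small in its period; the possibility that such basins are negligible is discussed in \cite{B2}. The next result shows that the full basins are not.

\begin{mytheorem}\label{thm:slow}
Let $U$ and $p$ be as in Theorem~\ref{thm:main}, and let $a_j\to0$ be any sequence of positive numbers. Then for a topologically generic $F\in U$ and every open set $Y$ that meets $W^s(\orb p)$ there are infinitely many $j$ such that
$$\Leb\{z\in Y: z \text{ is attracted to a sink of period greater than } j\}>a_j.$$
\end{mytheorem}

Our setting is that of I.~Shilin \cite{Sh}, who proved under the same hypothesis that the Milnor attractor is generically Lyapunov unstable. His capture lemma says that a small perturbation of a tangency sends a piece of $W^u(p)$ into the basin of a sink. This is an open condition, so it can be combined with the Baire argument of Newhouse. Our Lemma~\ref{lem:capture} plays a similar role and is quantitative: many sinks capture pieces of $W^u(p)$ at once, and with these pieces they capture a total volume that does not depend on the number of sinks.

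Three known ideas enter the proof. Tangencies of high order are produced by the method of S.~Gonchenko, L.~Shilnikov and D.~Turaev \cite{GTS,GST} (see also \cite{Ka}); we give a proof that works in any dimension. The volume is transported along a chain of returns to the tangency, in the spirit of the wandering domains of \cite{CV,KS}. Horseshoes of large dimension are obtained by the oscillating perturbation of Newhouse \cite{N78}.

We do not treat analytic maps or typicality in the sense of Kolmogorov, and we obtain the lower bound only along a sequence of scales, as in \cite{BBo}.

\section{Preliminaries}\label{sec:prelim}

A property is \emph{topologically generic}, or simply \emph{generic}, in an open set of diffeomorphisms if it holds on a residual subset of this set. Sinks and saddles are always periodic and hyperbolic. The invariant probability measure on the orbit of a periodic point $\gamma$ is denoted by $\mu_\gamma$. Hyperbolic continuations keep the names of the original objects.

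\begin{defin}
A saddle is \emph{sectionally dissipative} if exactly one of its multipliers lies outside the unit circle and the product of this multiplier with any other one has modulus less than one.
\end{defin}

\begin{defin}
A \emph{homoclinic tangency} associated with $p$ is a point where $W^u(\orb p)$ and $W^s(\orb p)$ meet non-transversally. An open set $U\subset\Diff^r(M)$ has a \emph{persistent tangency} associated with a sectionally dissipative saddle $p$ if this saddle continues over $U$, stays sectionally dissipative, and has a homoclinic tangency for a dense subset of $U$.
\end{defin}

A \emph{horseshoe} is a transitive, locally maximal hyperbolic set homeomorphic to the Cantor set. We use the following standard facts \cite{KH,N80,PT}.

\begin{itemize}
\item[(H1)] Fine pseudo-orbits in a horseshoe $\Lambda$ are shadowed by orbits in $\Lambda$, and two orbits that stay close during a time interval are exponentially close in its middle. Periodic measures are dense among the invariant measures on $\Lambda$ \cite{Si}. If $F^P(p)=p$ for some $p\in\Lambda$, then $F^P$ is topologically mixing on an open and closed part of $\Lambda$ containing $p$.
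\item[(H2)] Finitely many homoclinically related horseshoes and saddles are contained in one horseshoe.
\item[(H3)] On a surface, let $d_s(\Lambda)$ and $d_u(\Lambda)$ be the Hausdorff dimensions of the intersections of $\Lambda$ with a local stable and a local unstable manifold. They do not depend on the chosen manifolds, equal the corresponding box dimensions, and vary continuously with the map in the $C^1$ topology \cite{PV1}. For a $C^2$ map the box dimension of $\Lambda$ is $d_s(\Lambda)+d_u(\Lambda)$.
\end{itemize}

To state the two cases of Theorem~\ref{thm:main} together, we put
$$d(F)=\begin{cases}1+\sup\{d_s(\Lambda):\Lambda\ni p\text{ is a horseshoe}\},&\dim M=2,\\ 1,&\dim M\ge3,\end{cases}$$
where the supremum of the empty set is zero. By (H3), $d(F)$ is lower semicontinuous.

\section{A sufficient condition for high emergence}

\begin{prop}\label{prop:suff}
Let $Y$ be open and $m,\eta>0$. Suppose that $F$ has sinks $\gamma_1,\dots,\gamma_N$ such that
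\begin{itemize}
\item $W(\mu_{\gamma_i},\mu_{\gamma_j})>2\eta$ for $i\ne j$;
\item the basin of each $\gamma_i$ meets $Y$ in a set of volume greater than $m/N$.
\end{itemize}
Then $\E_{G,Y}(m\eta/2)>N/2$ for every $G$ that is $C^1$-close enough to $F$.
\end{prop}

\begin{proof}
Both assumptions are open, since sinks vary continuously and a compact subset of a basin stays in the basin after a small perturbation. So we may take $G=F$. Consider any list of at most $N/2$ probability measures. Each of them is $\eta$-close to at most one $\mu_{\gamma_i}$. Hence at least $N/2$ of the measures $\mu_{\gamma_i}$ are farther than $\eta$ from the whole list. On the basin of $\gamma_i$ the empirical measures converge to $\mu_{\gamma_i}$. By Fatou's lemma, the upper limit in the definition of emergence exceeds $\frac N2\cdot\frac mN\cdot\eta$.
\end{proof}

The measures that our sinks will imitate are supplied by the next proposition. The coding argument is that of \cite[Section 1.3]{BBo}. We add marked points to it, which makes any assumption of conformality unnecessary.

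\begin{prop}\label{prop:many}
Let $\Lambda$ be a horseshoe whose upper box dimension is greater than $d>0$. Then for arbitrarily small $\eta>0$ there are more than $\exp(\eta^{-d})$ invariant probability measures on $\Lambda$ with pairwise distances greater than $\eta$.
\end{prop}

\begin{proof}
There is $d'>d$ such that, for arbitrarily small $\e$, the set $\Lambda$ contains $K\ge\e^{-d'}$ points with pairwise distances at least $3\e$. Each of them is $\e$-close to a periodic point of $\Lambda$ of period at most $l=C\log(1/\e)$. Indeed, take a piece of orbit of length comparable to $\log(1/\e)$ centered at the point, close it up by a pseudo-orbit of bounded length, and apply (H1). We get periodic points $z_1,\dots,z_K$ that are $\e$-separated.

Join $i$ and $j\ne i$ by an edge if the orbit of $z_i$ enters the open ball $B(z_j,\e/2)$. These balls are disjoint, so there are at most $Kl$ edges. By Tur\'an's theorem, some $K/(2l+1)$ vertices span no edge. Choose $2n$ of them, with $n\ge K/(6l)$, and denote the corresponding points by $z_{i,a}$, where $1\le i\le n$ and $a\in\{0,1\}$.

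By Hoeffding's inequality a Hamming ball of radius $n/4$ in $\{0,1\}^n$ has at most $2^ne^{-n/8}$ elements. So there are at least $e^{n/8}$ words any two of which differ in at least $n/4$ places. For such a word $\omega$ put $\nu_\omega=\frac1n\sum_i\mu_{z_{i,\omega_i}}$. Given two words $\omega\ne\omega'$, consider the $1$-Lipschitz function
$$\psi(z)=\max_{i:\,\omega_i\ne\omega'_i}\big(\e/2-\dist(z,z_{i,\omega_i})\big)^+.$$
It vanishes on the support of $\nu_{\omega'}$, whereas $\int\psi\,d\nu_\omega\ge\frac14\cdot\frac1l\cdot\frac\e2$. It remains to take $\eta=\e/(9l)$ and to note that $n/8>\eta^{-d}$ for small $\e$.
\end{proof}

\section{The Newhouse phenomenon and emergence}

\subsection{Newhouse domains}

Open sets to which Theorems~\ref{thm:main} and~\ref{thm:slow} apply are provided by the following classical results.

\begin{thm}[Newhouse \cite{N74,N79}; Palis, Viana \cite{PV2}]\label{thm:NPV}
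Any $C^2$-diffeomorphism with a homoclinic tangency associated with a sectionally dissipative saddle is $C^2$-approximated by open sets that have a persistent tangency associated with a sectionally dissipative saddle. A generic diffeomorphism in such a set has infinitely many sinks.
\end{thm}

If $\dim M\ge3$, there are also open sets of this kind in $\Diff^1(M)$; see \cite{N80,A}.

\subsection{Consequences and sharpness}

Theorems~\ref{thm:main} and~\ref{thm:NPV} give at once the following statement.

\begin{cor}
Any $C^2$-diffeomorphism with a homoclinic tangency associated with a sectionally dissipative saddle lies in the closure of a $C^2$-open set where the order of emergence is generically at least one.
\end{cor}

For the bound on the whole manifold it does not matter which saddle has the tangency. The next corollary is proved in Section~\ref{sec:reduction}.

\begin{cor}\label{cor:any}
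Let $U\subset\Diff^r(M)$, $1\le r\le\infty$, be an open set in which a dense set of diffeomorphisms have a homoclinic tangency associated with some sectionally dissipative saddle. Then $\ord(F,M)\ge1$ for a generic $F\in U$.
\end{cor}

\begin{rem}
S.~Crovisier, E.~Pujals and M.~Sambarino have announced (see \cite{C}) that for $r=1$ the hypothesis of Corollary~\ref{cor:any} holds whenever generic maps in $U$ have infinitely many sinks. If this is granted, locally generic coexistence of infinitely many sinks always entails high emergence in the $C^1$ topology. We do not use their result.
\end{rem}

\begin{rem}\label{rem:sharp}
The number $1$ in Theorem~\ref{thm:main} cannot be replaced by a larger universal constant. Let $F$ map a closed planar disk into its interior $Y$, with $\|dF\|\le A$ and $|\det dF|\le b$ on the disk, where $b<1<A$. By \cite{H}, the upper box dimension of the maximal attractor in $Y$ is at most
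$$1+\frac{\log A}{\log A+|\log b|}<2.$$
The empirical measures of points of $Y$ uniformly approach the set of probability measures on this attractor. The covering numbers of that set have order at most the box dimension of the attractor \cite[Section 1.3]{BBo}, so the same number bounds $\ord(F,Y)$. Strongly dissipative H\'enon-like maps provide Newhouse domains with $A$ bounded and $b$ arbitrarily small.
\end{rem}

\subsection{Reduction of the theorems to a capture lemma}\label{sec:reduction}

\begin{lem}[capture of a fixed volume]\label{lem:capture}
Let $F\in\Diff^r(M)$, $1\le r\le\infty$, have a homoclinic tangency associated with a sectionally dissipative saddle $p$. Let $Y$ be an open set that meets $W^s(\orb p)$, let $d<d(F)$, and let $\U$ be a neighborhood of $F$. Then there are $G\in\U$, a horseshoe $\Lambda\ni p$ of $G$ with upper box dimension greater than $d$, and numbers $m,\vartheta\in(0,1)$ with the following property.

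For any $G$-invariant probability measures $\nu_1,\dots,\nu_N$ on $\Lambda$ and any $\eta>0$ there is $H\in\U$ with sinks $\gamma_1,\dots,\gamma_N$ of periods greater than $1/\eta$ such that, for each $j$,
\begin{itemize}
\item[a)] $W\big(\mu_{\gamma_j},\,(1-\vartheta)\mu_p+\vartheta\nu_j\big)<\eta$;
\item[b)] the basin of $\gamma_j$ contains an arc of $W^u(p)$ and meets $Y$ in a set of volume greater than $m/N$.
\end{itemize}
\end{lem}

The point of the lemma is that $m$ and $\vartheta$ are chosen before $N$. It is proved in Section~\ref{sec:proof}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y$ be an element of a countable base of the topology of $M$, let $d>0$ be rational, and let $j\in\mathbb N$. Denote by $\mathcal V$ the open set of those $F\in U$ for which $Y$ meets $W^s(\orb p)$ and $d<d(F)$. Denote by $\mathcal G$ the interior of the set of those $F\in U$ for which $\E_{F,Y}(\e)>\exp(\e^{-d})$ for some $\e<1/j$.

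We claim that $\mathcal G$ is dense in $\mathcal V$. Any nonempty open set $\U\subset\mathcal V$ contains a map with a tangency. Apply Lemma~\ref{lem:capture} to this map, and choose $d'>d$ smaller than the upper box dimension of $\Lambda$. By Proposition~\ref{prop:many}, for arbitrarily small $\eta$ there are $N>\exp(\eta^{-d'})$ invariant measures $\nu_i$ on $\Lambda$ with pairwise distances greater than $\eta$. The measures $(1-\vartheta)\mu_p+\vartheta\nu_i$ are more than $\vartheta\eta$ apart. Lemma~\ref{lem:capture}, used with precision $\vartheta\eta/4$, gives $H\in\U$ with $N$ sinks whose measures are more than $\vartheta\eta/2$ apart. By Proposition~\ref{prop:suff}, all maps near $H$ have emergence greater than $N/2$ on $Y$ at the scale $\e=m\vartheta\eta/8$. As $m$ and $\vartheta$ do not depend on $\eta$, for small $\eta$ we have $\e<1/j$ and $N/2>\exp(\e^{-d})$. Hence $H\in\mathcal G$.

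Thus $\mathcal G\cup(U\setminus\overline{\mathcal V})$ is open and dense in $U$. Let $F$ belong to all these sets, for all $Y,d,j$. Then $\ord(F,Y)\ge d(F)$ for every element $Y$ of the base that meets $W^s(\orb p)$. Any open set that meets $W^s(\orb p)$ contains such an element.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:any}]
Take $Y=M$ and $d<1$. The same argument shows that $\mathcal G$ is dense in $U$, since Lemma~\ref{lem:capture} concerns a single tangency.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Fix $Y$ from the base and $j_0\in\mathbb N$. The inequality of the theorem, for some $j>j_0$, is an open condition. It is dense among the maps for which $Y$ meets $W^s(\orb p)$: apply Lemma~\ref{lem:capture}, choose $j>j_0$ with $a_j<m$, and take $N=1$ and $\eta<1/j$. We conclude as above.
\end{proof}

\section{Proof of the capture lemma}\label{sec:proof}

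\subsection{Model example}

This subsection only explains the idea. Let $L(x,v)=(\s x,\lambda v)$ be a linear saddle in the plane, with $0<\lambda<1<\s$ and $\lambda\s<1$. Suppose that some iterate $T$ of the map takes a neighborhood of $(1,0)$ to a neighborhood of $(0,1)$ by the formula
$$T(1+t,v)=(v+\varphi(t),\,1-t).$$
For $\varphi=0$ a whole segment of the unstable axis lands on the stable axis. We regard $\varphi$ as the perturbation. The return map $L^n\circ T$ is
$$(t,v)\mapsto\big(\s^n(v+\varphi(t))-1,\ \lambda^n(1-t)\big).$$

Put $\varphi=\s^{-n}(1+c)$ on an interval $I$ centered at $c$. For large $n$ the rectangle $I\times[-2\lambda^n,2\lambda^n]$ is mapped into itself, and all of $I$ is captured by a sink. Disjoint intervals can be treated independently, so we can have as many sinks as we like. However, many sinks with distant measures require a large $n$, and then the rectangles are far too thin for Proposition~\ref{prop:suff}.

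The remedy is to postpone the capture. Let $\s^n\varphi-1$ map $I$ affinely onto another interval $I'$. Then the rectangle is sent along $I'$, with a horizontal error of order $(\lambda\s)^n$, and it becomes thin enough to make a return of length $n+1$. Repeating this on a sequence of intervals, we press a set of fixed area against the unstable axis as tightly as we wish, by a perturbation of size about $\s^{-n}$. Only then do we cut this set into $N$ parts.

\subsection{General case for flat tangencies}\label{sec:flat}

In this subsection and the next one $F$ is $C^\infty$-smooth. We fix $k\ge2$, and \emph{small} means small in $C^k$. We assume that $\U$ contains all $C^\infty$-maps that are $C^k$-close enough to $F$.

\subsubsection*{Linearizing coordinates and passages}

Suppose that the multipliers of $p$ are distinct and non-resonant, and put $P=2\per(p)$. By Sternberg's theorem \cite{St} there are $C^\infty$ coordinates $(x,v)\in\rr\times\rr^{\dim M-1}$ near $p$, defined on the closure of $\Pi=\{|x|<2,\ |v|<2\}$, in which $F^P$ has the form
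$$L(x,v)=(\s x,Dv),\qquad \s>1 .$$
We choose them so that $\lambda=\|D\|$ is the spectral radius of $D$. Sectional dissipativity means that $\lambda\s<1$. We take the chart so small that $\orb p$ is the only entire orbit in $\Omega=\bigcup_{0\le j\le P}F^j(\overline\Pi)$.

Every homoclinic orbit of $\orb p$ contains a point $q=(x_0,0)$ with $0<|x_0|<1$ and a later point $F^{n_T}(q)=(0,v_0)$ with $|v_0|<1$. We call the map $T=F^{n_T}$ near $q$ a \emph{passage} and write
$$T(x_0+t,v)=\big(h(t,v),V(t,v)\big),\qquad g(t)=h(t,0).$$
The passage is \emph{transverse} if $g'(0)\ne0$. It is a \emph{tangency of order $l\ge1$} if $g$ has a zero of multiplicity exactly $l+1$ at the origin; tangencies of order one are called \emph{quadratic}. It is \emph{flat} if $g\equiv0$ near the origin.

\begin{rem}\label{rem:modify}
A passage can be modified freely. Choose $j$ with $F^j(q)\notin\Omega$; then $0<j<n_T$. For a small neighborhood $Z$ of $q$, the set $F^j(Z)$ is disjoint from $\Omega$ and from the other iterates $F^{i}(Z)$, $0\le i\le n_T$. Its closure also misses any given compact invariant set that does not contain $q$. Let $\hat T$ be close to $T$ and equal to $T$ off a compact subset of $Z$. Replace $F$ on $F^j(Z)$ by $F^{j+1}\circ T^{-1}\circ\hat T\circ F^{-j}$. This small perturbation turns $T$ into $\hat T$. It changes neither $L$ nor the map near the given invariant set. In particular, finitely many distinct homoclinic orbits can be modified independently.

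When we say that a function is added to $h$ or $V$, we mean that it is added near $q$ and cut off by a bump function inside $Z$.
\end{rem}

For the rest of this subsection we assume that $F$ has a flat passage $T$, and we prove Lemma~\ref{lem:capture} in this case. Choose $\rho>0$ so that $|x_0|+\rho<1$ and so that on the set $Z_0=\{|t|\le\rho,\ |v|\le\rho\}\subset Z$ we have $h(t,0)=0$ and $|V|\le1$. Then
\begin{equation}\label{eq:flat}
|h(t,v)|+|\partial_th(t,v)|\le C|v|\quad\text{on }Z_0 .
\end{equation}
The letter $C$ stands for constants that do not depend on the lengths of the orbits under consideration. All our perturbations replace $h$ on $Z_0$ by $h+\varphi(t)$, where $\varphi$ is small and supported in $(-\rho,\rho)$. The letter $h$ will always refer to the unperturbed function. Fix a bump function $\chi$ supported in $(-2,2)$ and equal to $1$ on $[-1,1]$.

\subsubsection*{The funnel}

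For $i\ge0$ let $J_i$ be the interval with center $t_i$ and half-length $w_i$, where
$$t_i=\frac{\rho}{i+2},\qquad w_i=\frac{\rho}{10(i+3)^2}.$$
The concentric intervals of double length are disjoint. Near $J_i$ we use the coordinate $\tau=(t-t_i)/w_i$. Take a large $n$, put $n_i=n+i$, and define on the doubled $J_i$
$$\varphi(t)=\s^{-n_i}\,(x_0+t_{i+1}+w_{i+1}\tau)\,\chi(\tau).$$
Each derivative of $\varphi$ is bounded there by $\s^{-n-i}$ times a polynomial in $i$. So $\varphi$, extended by zero, is $C^\infty$-smooth, is flat at $t=0$, and is small for large $n$.

Let $B_i=J_i\times\{|v|\le\lambda^{n_i-1}\}$. On $B_i$ the return map $L^{n_i}\circ T$ of the perturbed diffeomorphism is
\begin{equation}\label{eq:funnel}
\tau'=\tau+\frac{\s^{n_i}h(t,v)}{w_{i+1}},\qquad v'=D^{n_i}V(t,v),
\end{equation}
where $\tau'$ is the coordinate on $J_{i+1}$.

\begin{prop}\label{prop:funnel}
Let $n$ be large enough. Then for every $i$ the first $i$ return maps take each horizontal segment $\{|\tau|\le\frac12\}\times\{v\}\subset B_0$ into $B_i$. The induced map of the coordinate $\tau$ moves points by at most $\frac1{10}$, and its derivative lies in $[\frac12,2]$.
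\end{prop}

\begin{proof}
By (\ref{eq:flat}) and (\ref{eq:funnel}), on $B_i$ we have $|v'|\le\lambda^{n_{i+1}-1}$ and $|\tau'-\tau|\le\e_i$, where $\e_i=C(\lambda\s)^{n_i}/w_{i+1}$.

Consider a curve $v=v(\tau)$ in $B_i$ with $|dv/d\tau|\le C_1\lambda^{n_i}\le1$. Along it $|d\tau'/d\tau-1|\le(1+C_1)\e_i$ and $|dv'/d\tau|\le C\lambda^{n_i}$, with $C$ independent of $C_1$. Put $C_1=2C/\lambda$. If $(1+C_1)\e_i\le\frac12$, the image is again a graph, with slope at most $C_1\lambda^{n_{i+1}}$. Since $\sum_i\e_i\to0$ as $n\to\infty$, the proposition follows by induction on $i$.
\end{proof}

We now fix $n$.

\subsubsection*{A horseshoe of large dimension}

The function $\varphi$ is still at our disposal on $[-\rho,-\rho/2]$. Divide this segment into $K$ equal parts and take the middle half of each part. We get $K$ intervals of half-length $\rho/(8K)$. On each of them introduce the affine coordinate $\tau\in[-1,1]$ and put $\varphi=\s^{-n'}\tau\chi(\tau)$. For fixed $K$ and large $n'$ this is a small perturbation.

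Rescale the second coordinate by $v=(\lambda/\s)^{n'/2}y$, and consider the $K$ boxes $\{|\tau|\le1,\ |y|\le1\}$. By (\ref{eq:flat}), on each box the return map $L^{n'}\circ T$ differs in $C^1$ by $O((\lambda\s)^{n'/2})$ from the map
$$(\tau,y)\mapsto(t',y')=(\tau-x_0,\,0).$$
The latter stretches each of the $K$ intervals over $[-\rho,\rho]$, with slope $8K/\rho$. Hence for large $n'$ the points that stay in the boxes form a horseshoe conjugate to the full shift on $K$ symbols. Along its unstable curves the coordinate $t$ is expanded by a factor of at most $9K/\rho$. So an unstable curve meets this horseshoe in a set of box dimension at least $\log K/\log(9K/\rho)$, which tends to $1$ as $K\to\infty$.

The local stable manifolds of the horseshoe are graphs over $\{|y|\le1\}$, so they cross the axis $\{v=0\}\subset W^u(p)$ transversally. Its local unstable curves are graphs over $\{|\tau|\le1\}$, and $T$ maps them transversally across $\{x=0\}\subset W^s(p)$, because $\varphi$ changes sign. Thus the horseshoe is homoclinically related to $p$.

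Let $G$ be the diffeomorphism obtained by both perturbations. We make them so small that $G$ is interior to the $C^k$-neighborhood of $F$ contained in $\U$, that $Y$ still meets $W^s(\orb p)$, and that $d<d(G)$. By (H2), $G$ has a horseshoe $\Lambda$ that contains $p$ and the horseshoe just constructed. On a surface we also include in $\Lambda$ a horseshoe through $p$ whose stable dimension is greater than $d-1$, if $d\ge1$; this horseshoe and $K$ are chosen before $n'$. For large $K$ the upper box dimension of $\Lambda$ is greater than $d$; on a surface this uses (H3). From now on $G$ and $\Lambda$ are fixed.

\subsubsection*{The volume}

Some iterate of $Y$ contains a neighborhood of a point of $\{x=0\}$ in $\Pi$. Applying a high power of $L$, we find $a\in\mathbb N$ and a closed ball $B'$ in the $v$-space such that the box
$$B=\{|\tau|\le\tfrac12\}\times B'\subset B_0$$
is contained in $G^a(Y)$. Then $H^{-a}(B)\subset Y$ for all $H$ that are $C^1$-close to $G$, and the Jacobians of $H^{-a}$ are bounded away from zero. By Fubini's theorem there is $m\in(0,1)$ with the following property.
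\begin{itemize}
\item[(V)] If a measurable set $S\subset B$ meets every horizontal segment of $B$ in a set of $\tau$-length at least $1/(5N)$, then $H^{-a}(S)$ is a subset of $Y$ of volume greater than $m/N$.
\end{itemize}

\subsubsection*{Excursions}

Let $\nu$ be a periodic measure on $\Lambda$. By (H1), for every large multiple $n_E$ of $P$ there is an orbit of $\Lambda$ that comes from $p$, follows the support of $\nu$, and returns to $p$, the whole trip taking time $n_E$. More precisely, there is a point $e\in\Lambda\cap\{v=0,\ |x|<1\}$ such that $G^{n_E}(e)\in\{x=0,\ |v|<1\}$ and the empirical measure of this piece of orbit tends to $\nu$ as $n_E\to\infty$. Write $E=G^{n_E}=(E_x,E_v)$ in our coordinates near $e$.

The vector $\partial_x$ at $e$ is unstable, and the unstable and stable directions on $\Lambda$ are uniformly transverse. So $|\partial_xE_x(e)|\ge1$ for large $n_E$. The derivatives of $G^{n_E}$ of order at most $k+1$ grow at most exponentially in $n_E$. The implicit function theorem therefore gives a constant $A>1$, which depends on $G$, $\Lambda$ and $k$ but not on $\nu$, such that the following holds for large $n_E$.
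\begin{itemize}
\item[(E1)] For $|\xi|,|v|\le A^{-n_E}$ the equation $E_x(x,v)=\xi$ has a solution $x=X(\xi,v)$ with $\|X\|_{C^k}\le A^{n_E}$.
\item[(E2)] On the $A^{-n_E}$-neighborhood of any point $(X(\xi,v),v)$ the map $E$ takes values in $\Pi$ and has $C^2$-norm at most $A^{n_E}$. During the first $n_E$ iterations this neighborhood stays $o(1)$-close to the orbit of $e$.
\end{itemize}

Choose $\beta\in(0,1)$ and then $\alpha>0$ so that
$$\lambda\s^{1+4\beta}<1,\qquad A^{3P\alpha}<\s^\beta,$$
and put $\vartheta=\alpha/(1+\alpha+\beta)$. This completes the choice of $G$, $\Lambda$, $m$ and $\vartheta$.

\subsubsection*{The sinks and the capture}

Let $\nu_1,\dots,\nu_N$ and $\eta$ be given. By (H1) we may assume that the measures $\nu_j$ are periodic. We will interrupt the funnel at a distant stage $i$. Put
$$s=n_i,\qquad s'=\lfloor\beta s\rfloor,\qquad n_E=P\lfloor\alpha s\rfloor .$$
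By the choice of $\alpha$ and $\beta$, the numbers
$$\s^{-s'}A^{n_E}\qquad\text{and}\qquad\zeta=(\lambda\s)^{s/2}\s^{s'}A^{2n_E}$$
tend to zero exponentially as $i\to\infty$. In contrast, $w_i$ decreases only polynomially. Let $E_j$ and $X_j$ be the maps constructed above for $\nu_j$ and this value of $n_E$.

Divide the segment $\{|\tau|\le\frac25\}\subset J_i$ into $N$ equal parts. Let $I_j$ be the middle half of the $j$-th part, and let $c_j$ be the $t$-coordinate of its center. On $I_j$ we redefine $\varphi$ by
\begin{equation}\label{eq:newphi}
\varphi(t)=\s^{-s'}X_j\big(\s^{-s}(x_0+c_j),\ D^{s'}V(t,0)\big),
\end{equation}
and on the rest of the $j$-th part we interpolate to the old $\varphi$ with a bump function. The arguments of $X_j$ are admissible, since $\s^{-s}$ and $\lambda^{s'}$ are at most $\s^{-s'}$. The $C^k$-norm of the change is at most
$$C(N/w_i)^k\big(\s^{-s'}A^{n_E}+\s^{-s}\big),$$
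which tends to zero as $i\to\infty$.

The point $q$ is still a point of tangency for $G$, so $q\notin\Lambda$. The intervals $J_i$ shrink to $t=0$. Hence, by Remark~\ref{rem:modify}, the change can be realized inside a small neighborhood of $q$ that does not depend on $i$, without altering the map on a fixed neighborhood of $\Lambda$. Let $H$ be the resulting diffeomorphism. Then $H\to G$ in $C^k$ as $i\to\infty$, so $H\in\U$ for large $i$. The excursions $E_j$ and the stages $0,\dots,i-1$ of the funnel are the same for $H$ as for $G$.

Rescale $v=(\lambda/\s)^{s/2}y$ and consider the box $Q_j=I_j\times\{|y|\le1\}$. We study on it the return map
$$R_j=L^s\circ E_j\circ\Phi,\qquad\text{where }\Phi=L^{s'}\circ T .$$
Formula (\ref{eq:newphi}) says that the $t$-coordinate of $R_j(t,0)$ equals $c_j$ for all $t\in I_j$. By (\ref{eq:flat}), the difference $\Phi(t,y)-\Phi(t,0)$ and its first derivatives in $t$ and $y$ are bounded by $C\s^{s'}(\lambda/\s)^{s/2}$. This is much less than $A^{-n_E}$, so (E2) applies. Also $|\partial_t\Phi(t,0)|\le CA^{n_E}$ by (E1).

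The map $L^s$ multiplies $x$ by $\s^s$. Consequently the function $t'-c_j$, where $t'$ is the $t$-coordinate of $R_j$, has $C^1$-norm at most
$$C\s^s\cdot A^{2n_E}\cdot\s^{s'}(\lambda/\s)^{s/2}=C\zeta .$$
The $y$-coordinate of $R_j$ equals $(\s/\lambda)^{s/2}D^s$ applied to the $v$-component of $E_j\circ\Phi$. Its $C^1$-norm is at most $C(\lambda\s)^{s/2}A^{2n_E}\le C\zeta$.

Thus $R_j$ is exponentially $C^1$-close to the constant map with value $(c_j,0)$, while the length of $I_j$ is only polynomially small. For large $i$ it is a contraction of $Q_j$ into its interior. Its fixed point is a sink $\gamma_j$ of $H$ whose basin contains $Q_j$, and in particular the arc $I_j\times\{0\}$ of $W^u(p)$.

The orbit of $\gamma_j$ consists of the passage $T$, of two linear pieces of lengths $Ps'$ and $Ps$, and of an excursion of length $n_E$. Its period is at least $s$. Away from their ends the linear pieces are exponentially close to $\orb p$. The excursion is $o(1)$-close to a piece of orbit whose empirical measure tends to $\nu_j$, and its share of the time tends to $\vartheta$. Therefore $\mu_{\gamma_j}\to(1-\vartheta)\mu_p+\vartheta\nu_j$ as $i\to\infty$, which gives a).

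Finally, by Proposition~\ref{prop:funnel}, the image of any horizontal segment of $B$ in $B_i$ projects over $\{|\tau|\le\frac25\}$. The points of the segment that arrive over $I_j$ form a set of $\tau$-length at least $1/(5N)$. They arrive in $Q_j$, because $\lambda^{s-1}<(\lambda/\s)^{s/2}$ for large $s$. Now b) follows from (V). This proves Lemma~\ref{lem:capture} for flat tangencies.

\subsection{Flatness requirement eliminated}

It remains to turn an arbitrary tangency into a flat one. We first multiply the tangency and then spend the copies on raising the order of one of them, following the plan of \cite{GTS,GST}.

\subsubsection*{Preliminary perturbations}

Let $F$ be as in Lemma~\ref{lem:capture}. We may approximate it by a $C^\infty$-map with a tangency: smoothing changes $g(0)$ and $g'(0)$ only slightly, and a small modification of the passage makes them zero again. Next we may assume that $p$ has both a tangency and a transverse homoclinic orbit. Indeed, it is proved in \cite[Section 5.3]{Sh} that if a sectionally dissipative saddle has a tangency, then after an arbitrarily $C^\infty$-small perturbation it has a tangency and a transverse homoclinic orbit at the same time.

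Perturbing the multipliers and restoring the tangency in the same way, we arrange the following.
\begin{itemize}
\item The tangency is quadratic.
\item The multipliers of $p$ are non-resonant, and their moduli are distinct except for complex conjugate pairs.
\item If the leading eigenvalue of $D$ is real, then $\log\lambda/\log\s$ is irrational. If the leading eigenvalues are $\lambda e^{\pm i\theta}$, then $1$, $\theta/2\pi$ and $\log\lambda/\log\s$ are rationally independent.
\end{itemize}
From now on $L$ does not change.

Say that a covector $\ell$ and a vector $u$ of the $v$-space are \emph{in general position} if $\ell$ does not vanish on the leading eigenspace of $D$ and $u$ has a nonzero component in this eigenspace. In this case Kronecker's theorem gives a number $b\ne0$ such that for every $c>0$ there are sequences $i,j\to\infty$ along which
\begin{equation}\label{eq:kron}
\lambda^{-i}\ell(D^iu)\to b,\qquad\lambda^i\s^j\to c .
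\end{equation}

\subsubsection*{From one tangency to two}

\begin{prop}\label{prop:double}
Suppose that $F$ has a transverse passage $T_0$ and a quadratic tangency $T$. Then an arbitrarily small perturbation replaces $T$ by two quadratic tangencies on distinct orbits. It keeps a transverse passage and does not affect any given finite set of other homoclinic orbits.
\end{prop}

\begin{proof}
Let $T_0(x_1,0)=(0,v_1)$ and $\ell=\partial_vh(0,0)$. By adding a small linear function of $v$ to $h$ and a small constant to the $v$-component of $T_0$, we put $\ell$ and $v_1$ in general position.

The $T_0$-image of the $x$-axis is a graph $v=u(x)$ with $u(0)=v_1$. The $T_0$-preimage of $\{x=0\}$ is a graph $x=\omega(v)$ with $\omega(0)=x_1$. Iterating $L$, we see that for large $i$ and $j$ the graphs of
$$u_i(t)=D^iu\big(\s^{-i}(x_0+t)\big),\qquad\omega_j(v)=\s^{-j}\omega(D^jv)$$
are a piece of $W^u(\orb p)$ near $q$ and a piece of $W^s(\orb p)$ near $T(q)$. Put $u_\infty=0$ and $\omega_\infty=0$.

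Add $\mu+\beta\ell(v)$ to $h$, with small $\mu$ and $\beta$. The image of the first graph meets the second one at the zeros of the function
$$t\mapsto h(t,u_i(t))+\mu+\beta\ell(u_i(t))-\omega_j\big(V(t,u_i(t))\big).$$
It differs from $g+\mu$ by $O(\lambda^i+\s^{-j})$ in $C^2$. So it has a unique, non-degenerate critical point near zero, and the critical value is
$$c_{ij}=\mu+(1+\beta)\,\ell(D^iv_1)-\s^{-j}x_1+o(\lambda^i+\s^{-j}).$$
Here the remainder does not depend on $\mu$, and it is continuous in $\beta$ and uniformly small. For an infinite index the corresponding terms are absent. If $c_{ij}=0$, we have a quadratic tangency.

Take $i,j$ as in (\ref{eq:kron}), for the vector $v_1$ and $c=|x_1/b|$. If $b$ and $x_1$ have the same sign, then
$$c_{ij}-c_{\infty\infty}=\lambda^i\big(b\beta+o(1)\big).$$
If they have opposite signs, the same expression holds for $c_{i\infty}-c_{\infty j}$. In either case the difference vanishes for some $\beta=o(1)$, and then a choice of $\mu=o(1)$ makes both critical values zero. The two points of tangency near $q$ are different, and the orbit of each crosses the support of the last modification only once. So their orbits are distinct.
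\end{proof}

\subsubsection*{Raising the order}

\begin{prop}\label{prop:raise}
Suppose that $F$ has a tangency $T$ of order $l\ge1$ and, on another orbit, a quadratic tangency $\tilde T$. Then an arbitrarily small perturbation creates a tangency of order $l+1$. It does not affect any given finite set of other homoclinic orbits.
\end{prop}

\begin{proof}
We mark the data of $\tilde T$ with a tilde. Adding a small linear function of $t$ to $V$ and a small linear function of $v$ to $\tilde h$, we put $\partial_v\tilde h(0,0)$ and $\partial_tV(0,0)$ in general position. This does not change the orders. By the Morse lemma with parameters, for a suitable choice of the sign,
$$\pm\tilde h(\tilde t,v)=\Theta(\tilde t,v)^2-K(v),$$
where $\Theta(0,0)=0$, $\partial_{\tilde t}\Theta>0$, $K(0)=0$ and $dK(0)=\mp\partial_v\tilde h(0,0)$. Let $\tilde t=\Xi(\Theta,v)$ be the inverse of $\Theta$ in the first variable. Write $V(t)=V(t,0)$ and put
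$$\kappa_n(t)=\lambda^{-n}\big[K(D^nV(t))-K(D^nV(0))\big].$$
These functions are bounded in $C^{l+3}$ and vanish at zero. By (\ref{eq:kron}), along some sequence of $n$ we have $\kappa_n'(0)\to b\ne0$. We consider only these $n$.

Let $\delta>0$ be small. Adding a constant of size $O(\lambda^n)$ to $\tilde h$, we achieve that
\begin{equation}\label{eq:factor}
\pm\tilde h(\tilde t,D^nV(t))=\Theta(\tilde t,D^nV(t))^2-S(t)^2,\qquad S(t)=\epsilon\,\lambda^{n/2}\sqrt{\delta+\kappa_n(t)},
\end{equation}
for $t$ near zero. The sign $\epsilon=\pm1$ is chosen below. Define
$$\psi(t)=\s^{-n}\big[\tilde x_0+\Xi\big(S(t),D^nV(t)\big)\big].$$
By construction, $\tilde T\circ L^n$ takes the curve $t\mapsto(\psi(t),V(t))$ into $\{x=0\}$.

Let us find the derivatives of $\psi$ at zero. Substitute $t=\delta\tau$ and let $n\to\infty$, $\delta\to0$. On a fixed neighborhood of $\tau=0$ we have, in $C^{l+2}$,
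$$S(\delta\tau)=\epsilon(\lambda^n\delta)^{1/2}\big(\sqrt{1+b\tau}+o(1)\big),\qquad D^nV(\delta\tau)=D^nV(0)+O(\lambda^n\delta).$$
Since $\partial_\Theta\Xi(0,0)\ne0$ and all derivatives of $\sqrt{1+b\tau}$ at zero are nonzero, there are constants $b_j\ne0$ such that
$$\psi^{(j)}(0)=\s^{-n}\lambda^{n/2}\,\delta^{1/2-j}\big(\epsilon b_j+o(1)\big),\qquad 1\le j\le l+2 .$$
Choose $\epsilon$ and $\delta=\delta_n$ from the equation
$$\epsilon b_{l+1}\,\s^{-n}\lambda^{n/2}\,\delta^{-l-1/2}=g^{(l+1)}(0).$$
This is possible because $g^{(l+1)}(0)\ne0$, and it gives $\delta_n\to0$. Then
$$\psi^{(j)}(0)\to0\ \ (0\le j\le l),\qquad\psi^{(l+1)}(0)\to g^{(l+1)}(0),\qquad|\psi^{(l+2)}(0)|\to\infty .$$
Hence the Taylor polynomial $\varphi$ of degree $l+1$ of $\psi-g$ tends to zero. Add $\varphi(t)$ to $h$. For large $n$ the function $g+\varphi-\psi$ has a zero of multiplicity exactly $l+2$ at the origin.

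Now consider the passage $\tilde T\circ L^n\circ T$ at $q$. By (\ref{eq:factor}), its $x$-component along the unstable axis is $\pm(\Theta-S)(\Theta+S)$, where $\Theta$ is evaluated at $\big(\s^n(g+\varphi)(t)-\tilde x_0,\,D^nV(t)\big)$. The first factor is $g+\varphi-\psi$ times a non-vanishing function. The second one equals $2S(0)\ne0$ at $t=0$. So this passage is a tangency of order $l+1$.
\end{proof}

\subsubsection*{End of the proof}

Let $F$ and $\U$ be as in Lemma~\ref{lem:capture}. Shrinking $\U$, we may assume that $Y$ meets $W^s(\orb p)$ and $d<d(\cdot)$ throughout $\U$. Make the preliminary perturbations inside $\U$. Then choose $k\ge2$ such that $\U$ contains all $C^\infty$-maps that are $C^k$-close enough to the resulting one.

Applying Proposition~\ref{prop:double} $k-1$ times, we obtain $k$ quadratic tangencies on distinct orbits. Applying Proposition~\ref{prop:raise} $k-1$ times, we obtain a tangency of order $k$, for which $g(t)=O(t^{k+1})$. Subtract $\chi(t/\rho)\,g(t)$ from $h$, with a fixed cut-off in $v$. The $C^k$-norm of this perturbation is $O(\rho)$, and it makes the passage flat. Section~\ref{sec:flat} applies to the new map, which completes the proof of Lemma~\ref{lem:capture}, and with it the proofs of Theorems~\ref{thm:main} and~\ref{thm:slow}. \qed

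\begin{thebibliography}{KNS}

\bibitem[A]{A} M. Asaoka: Hyperbolic sets exhibiting $C^1$-persistent homoclinic tangency for higher dimensions, Proc. Amer. Math. Soc. \textbf{136} (2008).

\bibitem[B1]{B1} P. Berger: Emergence and non-typicality of the finiteness of the attractors in many topologies, Proc. Steklov Inst. Math. \textbf{297} (2017), 1--27.

\bibitem[B2]{B2} P. Berger: Complexities of differentiable dynamical systems, arXiv:1910.11635.

\bibitem[B3]{B3} P. Berger: Emergence in dynamical systems, arXiv:2609.28264.

\bibitem[BBi]{BBi} P. Berger, S. Biebler: Emergence of wandering stable components, J. Amer. Math. Soc. \textbf{36} (2023), 397--482.

\bibitem[BBo]{BBo} P. Berger, J. Bochi: On emergence and complexity of ergodic decompositions, Adv. Math. \textbf{390} (2021), 107904.

\bibitem[CV]{CV} E. Colli, E. Vargas: Non-trivial wandering domains and homoclinic bifurcations, Ergod. Th. Dynam. Systems \textbf{21} (2001), 1657--1681.

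\bibitem[C]{C} S. Crovisier: Dynamics of $C^1$-diffeomorphisms: global description and prospects for classification, arXiv:1405.0305.

\bibitem[GTS]{GTS} S. Gonchenko, D. Turaev, L. Shilnikov: Homoclinic tangencies of an arbitrary order in Newhouse domains, J. Math. Sci. \textbf{105} (2001), 1738--1778.

\bibitem[GST]{GST} S. Gonchenko, D. Turaev, L. Shilnikov: Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps, Nonlinearity \textbf{20} (2007), 241--275.

\bibitem[H]{H} B. Hunt: Maximum local Lyapunov dimension bounds the box dimension of chaotic attractors, Nonlinearity \textbf{9} (1996), 845--852.

\bibitem[Ka]{Ka} V. Kaloshin: Generic diffeomorphisms with superexponential growth of number of periodic orbits, Comm. Math. Phys. \textbf{211} (2000), 253--271.

\bibitem[KH]{KH} A. Katok, B. Hasselblatt: Introduction to the modern theory of dynamical systems, Cambridge University Press, 1995.

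\bibitem[KNS]{KNS} S. Kiriki, Y. Nakano, T. Soma: Emergence via non-existence of averages, Adv. Math. \textbf{400} (2022), 108254.

\bibitem[KS]{KS} S. Kiriki, T. Soma: Takens' last problem and existence of non-trivial wandering domains, Adv. Math. \textbf{306} (2017), 524--588.

\bibitem[N1]{N74} S. Newhouse: Diffeomorphisms with infinitely many sinks, Topology \textbf{13} (1974), 9--18.

\bibitem[N2]{N78} S. Newhouse: Topological entropy and Hausdorff dimension for area preserving diffeomorphisms of surfaces, Ast\'erisque \textbf{51} (1978), 323--334.

\bibitem[N3]{N79} S. Newhouse: The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, Publ. Math. IH\'ES \textbf{50} (1979), 101--151.

\bibitem[N4]{N80} S. Newhouse: Lectures on dynamical systems, in: Dynamical Systems (C.I.M.E. Summer School, 1978), Birkh\"auser, 1980.

\bibitem[PT]{PT} J. Palis, F. Takens: Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations, Cambridge University Press, 1993.

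\bibitem[PV1]{PV1} J. Palis, M. Viana: On the continuity of Hausdorff dimension and limit capacity for horseshoes, Lecture Notes in Math. \textbf{1331}, Springer, 1988, 150--160.

\bibitem[PV2]{PV2} J. Palis, M. Viana: High dimension diffeomorphisms displaying infinitely many periodic attractors, Ann. of Math. \textbf{140} (1994), 207--250.

\bibitem[Sh]{Sh} I. Shilin: Locally topologically generic diffeomorphisms with Lyapunov unstable Milnor attractors, arXiv:1604.02437.

\bibitem[Si]{Si} K. Sigmund: Generic properties of invariant measures for Axiom A diffeomorphisms, Invent. Math. \textbf{11} (1970), 99--109.

\bibitem[St]{St} S. Sternberg: On the structure of local homeomorphisms of Euclidean $n$-space, II, Amer. J. Math. \textbf{80} (1958), 623--631.

\end{thebibliography}

\end{document}
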